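\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\hk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
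\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\fr}{\mathrm{f}}
\newcommand{\Tmax}{T_{\max}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Harmonic maps attract generic equivariant\\ Schr\"odinger maps of arbitrary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $|m|\ge3$, an $m$-equivariant Schr\"odinger map from $\R^2$ to $\mathbb S^2$ of degree $m$ is known to converge to a fixed harmonic map if its energy is close to the minimum $4\pi|m|$. We remove the assumption on the energy. The conclusion holds on an open, dense and connected subset of the whole energy class, which contains all maps of energy below $12\pi|m|$. Every other solution forms a tower of $J\ge3$ harmonic maps in infinite time, and the data leading to $J$ harmonic maps form a topological submanifold of codimension exactly $J-1$. The proof uses a virial identity truncated by a function of the dilation generator, and dispersive estimates for the flow linearized around a tower with large radiation.
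\end{abstract}

\tableofcontents

\section{Introduction and main results}

The \emph{Schr\"odinger flow} for maps $\bu:\R^2\to\mathbb S^2\subset\R^3$,
\begin{equation}\label{sm}
\bu_t=\bu\times\Delta\bu,\qquad \bu(0)=\bu_0,
\end{equation}
conserves the scale-invariant energy $\cE(\bu)=\frac12\int|\nabla\bu|^2dx$. We study its equivariant solutions with no restriction on the size of $\cE$. The following facts fix the setting.

\begin{itemize}
\item {\bf Equivariant maps.} Let $\hk=(0,0,1)$ and $R=\hk\times$. An $m$-equivariant map has the form $\bu=e^{m\theta R}\bv$ in polar coordinates $(r,\theta)$. We regard the profile $\bv$ as a function of $y=\log r$. Then
\begin{equation}\label{veq}
r^2\bv_t=\bv\times(\bv_{yy}+m^2R^2\bv),\qquad \cE=\pi\int_\R(|\bv_y|^2+m^2|R\bv|^2)\,dy .
\end{equation}
Finite energy forces $\bv(\pm\infty)\in\{\hk,-\hk\}$. Equation \eqref{veq} involves only $m^2$, and is invariant under the half-turn $\operatorname{diag}(1,-1,-1)$. So we may take $m>0$ and $\bv(+\infty)=\hk$. The resulting energy space $\cH$ has two components: the class $\Sigma_m$ where $\bv(-\infty)=-\hk$, and the maps of degree zero. On each we use the distance $\|\bv-\bv'\|_{H^1(dy)}$, which gives the $\dot H^1(\R^2)$ topology.

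\item {\bf Harmonic maps.} A profile joining opposite poles has $\cE\ge4\pi m$. Equality holds exactly for the \emph{bubbles}
\begin{equation}\label{bubble}
\bh^{\iota,s,\alpha}=(\cos\alpha\,\sech x,\ \sin\alpha\,\sech x,\ \iota\tanh x),\qquad x=m(y-\log s),
\end{equation}
with orientation $\iota=\pm1$, scale $s>0$ and angle $\alpha$. A \emph{tower} is a superposition
\begin{equation}\label{tower}
\bQ=\iota_1\hk+\sum_{j=1}^J(\bh_j-\iota_j\hk),\qquad \bh_j=\bh^{\iota_j,s_j,\alpha_j},\quad \iota_{j+1}=-\iota_j,\quad s_1>\dots>s_J .
\end{equation}
For $J=0$ it is a pole.

\item {\bf Asymptotic stability near minimal energy.} Call $(q,p)$ \emph{admissible} if $1/q+1/p=1/2$ and $2<q\le\infty$. Gustafson, Kang and Tsai \cite{GKT} proved that if $m\ge4$, $\bu_0\in\Sigma_m$ and $\cE(\bu_0)-4\pi m$ is small, then the solution is global, and there are continuous $s(t),\alpha(t)$ with
\begin{gather}
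\nabla\big[\bu-e^{m\theta R}\bh^{1,s(t),\alpha(t)}\big]\in L^q_tL^p_x([0,\infty)\times\R^2)\quad\text{for all admissible }(q,p),\label{gkt1}\\
s(t)\to s_+\in(0,\infty),\qquad\alpha(t)\to\alpha_+ .\label{gkt2}
\end{gather}
Gustafson, Nakanishi and Tsai \cite{GNT} reached $m=3$, and obtained uniform convergence to the harmonic map.

\item {\bf Other energies.} Scattering to a constant is known for radial maps \cite{GK}, and for $m=1$ and $\cE<4\pi$ \cite{BIKT}. On the other hand, for all $m\ge3$ and $J\ge2$, Yin \cite{Yin} recently constructed a solution of energy $4\pi mJ$ that approaches a tower of $J$ bubbles. So \eqref{gkt1}--\eqref{gkt2} cannot hold on all of $\Sigma_m$.
\end{itemize}

Our main result describes the set on which they do hold. Solutions are those of the continuous extension of the smooth flow to $\cH$ (Proposition \ref{lwp}).

\begin{theorem}[Main result]\label{main}
Let $m\ge3$. Every solution with data in $\Sigma_m$ is global. There is an open, dense, connected set $\cS_1\subset\Sigma_m$, containing every map of energy less than $12\pi m$, with the following properties.
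\begin{enumerate}
\item If $\bu_0\in\cS_1$, then \eqref{gkt1} and \eqref{gkt2} hold. Moreover $\bu(t)-e^{m\theta R}\bh^{1,s_+,\alpha_+}$ tends to zero uniformly, and is asymptotic in $\dot H^1$ to a free Schr\"odinger wave.
\item If $\bu_0\in\Sigma_m\setminus\cS_1$, then $\bu(t)$ has no uniform limit. The set $\Sigma_m\setminus\cS_1$ is a locally finite union of topological submanifolds of codimensions $2,4,6,\dots$.
\end{enumerate}
\end{theorem}

It follows from two theorems on the whole of $\cH$. The first assigns a number of bubbles to each solution. Put
\[
\gamma_j=\frac12\Big[\Big(\frac m{m-2}\Big)^{j-1}-1\Big],\qquad \omega_m=\frac{4m^2}\pi\sin\frac\pi m ,
\]
and identify $\C$ with the horizontal plane in $\R^3$.

\begin{theorem}[Asymptotics]\label{asym}
Let $m\ge3$ and $\bv_0\in\cH$. The solution is global. There are an integer $J\ge0$ and a tower $\bQ(t)$ of $J$ bubbles, with $\iota_1=1$ and continuous parameters, such that:
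\begin{enumerate}
\item $\nabla[\bu-e^{m\theta R}\bQ]\in L^q_tL^p_x([0,\infty)\times\R^2)$ for all admissible $(q,p)$;
\item for some solution $e^{im\theta}z^\fr$ of $(i\p_t+\Delta)(e^{im\theta}z^\fr)=0$ in $\dot H^1$,
\[
\|\bv-\bQ\|_{L^\infty}+\|\bv-\bQ-z^\fr\|_{H^1(dy)}\to0\quad\text{as }t\to\infty,\qquad \cE(\bu)=4\pi mJ+\cE(e^{im\theta}z^\fr);
\]
\item $t^{\gamma_j}s_j(t)\to s_j^+\in(0,\infty)$ and $\alpha_j(t)\to\alpha_j^+$, where for $j\ge2$
\[
\omega_m(s_j^+)^{m-2}=\gamma_j(s_{j-1}^+)^m,\qquad \alpha_j^+-\alpha_{j-1}^+\equiv(-1)^j\pi/2\pmod{2\pi}.
\]
\end{enumerate}
\end{theorem}

Let $\cS_J\subset\cH$ be the set of data that produce $J$ bubbles. The second theorem is the heart of the paper.

\begin{theorem}[Codimension of towers]\label{strata}
Let $m\ge3$. The function $J$ is upper semicontinuous on $\cH$. For $J\ge2$, the set $\cS_J$ is a topological submanifold of codimension $J-1$. That is, near each point of $\cS_J$ the pair $(\cH,\cS_J)$ is homeomorphic to $(\mathcal X\times\R^{J-1},\mathcal X\times\{0\})$, with $\mathcal X$ a Hilbert manifold.
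\end{theorem}

\begin{remark}
\begin{enumerate}
\item By \cite{Yin} and time reversal, each $\cS_J$ contains a map of energy $4\pi mJ$. So all the codimensions occur, and the threshold $12\pi m$ is sharp.
\item In degree zero, the same proof shows that scattering to the constant map holds on an open dense set containing all data of energy less than $8\pi m$.
\item The rates and angles in Theorem \ref{asym} are those of the examples in \cite{Yin}, where the formal parameter system and its stable and unstable directions also appear. Kim and Merle \cite{KM} proved the corresponding classification, with the same exponents, for the harmonic map heat flow in the scalar equivariant class. There $J$ is fixed by the boundary values.
\item Theorem \ref{asym} is false for $m=1$, where finite-time blow-up occurs \cite{MRR,Pe}; see also \cite{BT}. For $m=2$, solutions of nearly minimal energy are global, but the scale is not expected to converge \cite{BPT}.
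\end{enumerate}
\end{remark}

We now describe the approach. We work in the gauge of Chang, Shatah and Uhlenbeck \cite{CSU}, with the pair of fields used in \cite{BIKT}. In Section \ref{sec:gauge} we observe that a virial identity, found for radial maps by Gustafson and Koo \cite{GK}, has a good sign for all equivariant maps. The virial is not controlled by the energy, so in Section \ref{sec:est} we truncate it with a bounded function of the dilation generator. Such multipliers were used for linear equations by Soffer \cite{So}. Away from the origin the problem is one-dimensional and subcritical. This makes the truncation errors small, and gives a space-time bound that depends only on the energy.

Section \ref{sec:dyn} derives the equations for the scales and angles. The localized orthogonality condition, the correction of the parameters, and the need for a further correction when $m=3$ all come from \cite{GNT}. Theorem \ref{asym} is proved in Section \ref{sec:asym}. In Section \ref{sec:inst} we show that the linearized flow preserves a cone around the rotations of the inner bubbles, and deduce Theorem \ref{strata} by a graph transform. There the virial also prevents a solution that leaves a tower from returning to it, in the spirit of the one-pass theorem of Nakanishi and Schlag \cite{NS}. Section \ref{sec:main} proves Theorem \ref{main}. The local theory and a linear estimate are in the appendices.

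\begin{remark}[Notation]
From now on $m\ge3$. Unmarked integrals, $\|\cdot\|_p$, $H^{\pm1}$, convolutions and $\langle f,g\rangle=\int f\bar g$ refer to $dy$ on $\R$. We write $L^p_x=L^p(r\,dr)$, and $(f,g)$ for the inner product of $L^2_x$. Also $D=-i\p_y$. The dot product is extended bilinearly to $\C^3$, while for $a,b\in\C$ we put $a\cdot b=\Re(a\bar b)$.
\end{remark}

\section{The gauge and the virial identity}\label{sec:gauge}

Call a solution \emph{regular} if $\bu-\hk$ is smooth in $t$ with values in the Schwartz class. Regular data are dense in $\cH$. The next result is proved in Section \ref{sec:lwp}.

\begin{proposition}\label{lwp}
The flow of regular solutions extends uniquely to a continuous local flow on $\cH$. Its orbits solve \eqref{veq} weakly and conserve the energy. They satisfy $\nabla\bu\in L^q_tL^p_x$ on compact time intervals, for admissible $(q,p)$. Regular data stay regular up to the maximal time $\Tmax$. If $\Tmax<\infty$, then $\nabla\bu\notin L^4([0,\Tmax)\times\R^2)$.
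\end{proposition}

Let $\be$ solve $\be_y=-(\bv_y\cdot\be)\bv$ with $\be(+\infty)=(1,0,0)$, and put $\bE=\be+i\bv\times\be$. Define
\begin{gather*}
\Psi=\bv_y\cdot\bE,\qquad \nu=\hk\cdot\bE,\qquad T=r^2\tau=(\bv_{yy}+m^2R^2\bv)\cdot\bE,\\
\mu=mv_3,\qquad A=\Psi+m\nu,\qquad B=\Psi-m\nu .
\end{gather*}
Then $|\nu|=|R\bv|$, and $r^{-2}|AB|$ is the modulus of the Hopf differential of $\bu$. Direct differentiation gives
\begin{equation}\label{comp}
\nu_y=-v_3\Psi,\qquad \mu_y=\tfrac14(|A|^2-|B|^2),\qquad T=\Psi_y+m\mu\nu=A_y+\mu A=B_y-\mu B .
\end{equation}

We compute time derivatives for regular solutions. For these, $\Psi,\nu,\tau$ and their $y$-derivatives are $O(r^m)$ at the origin and decay rapidly at infinity. Let $S=\be_t\cdot(\bv\times\be)$ and $D_t=\p_t+iS$. Since $\bv_t\cdot\bE=i\tau$ and the sphere has curvature one,
\begin{equation}\label{evol}
D_t\Psi=i\tau_y,\qquad D_t\nu=-iv_3\tau,\qquad S_y=-\Psi\cdot\tau .
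\end{equation}
By \eqref{comp}, $\p_y(A\cdot B)=2\Psi\cdot T$. Hence
\begin{equation}\label{S}
r^2S=N-\tfrac12A\cdot B,\qquad N(y)=\int_y^\infty e^{2(y-y')}A\cdot B\,dy' .
\end{equation}

If $\bv$ depends on a parameter, with derivative $\dot\bv$ and $\xi=\dot\bv\cdot\bE$, then the covariant derivative of $T$ in that parameter is
\[
\xi_{yy}+|\Psi|^2\xi-(\Psi\cdot\xi)\Psi+m^2(\nu\cdot\xi)\nu-\mu^2\xi .
\]
Apply this first to the parameter $t$, and then to a family of solutions. Using \eqref{S} and $AB=\Psi^2-m^2\nu^2$, we obtain
\begin{align}
iT_t&=-\tau_{yy}+\cU\tau,\qquad \cU w:=(\mu^2+N-|\Psi|^2)w-\tfrac12AB\bar w,\label{Teq}\\
ir^2\xi_t&=-\xi_{yy}+(\mu^2+N-|\Psi|^2)\xi+\tfrac12AB\bar\xi .\label{lin}
\end{align}
Let $M\ge1+\cE$, and let $n(\Psi)=\frac12|\Psi|^2\Psi$. Then
\begin{equation}\label{U}
\cU=\cU_0-dn(\Psi),\qquad |\cU_0|\lec M,\qquad|\p_y\cU_0|\lec M+|\Psi|^2 ,
\end{equation}
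where $\cU_0w=(\mu^2+N)w+\frac12m^2\nu^2\bar w$ is symmetric as a real linear map.

\begin{lemma}\label{virial}
For regular solutions,
$\displaystyle\frac d{dt}\Im\int\bar BT=\int r^{-2}\Big(2|T|^2+\frac12|AB|^2\Big)$.
\end{lemma}

\begin{proof}
We have $\Im\bar BT=\Im\bar BB_y$, $D_tB=i(\tau_y+\mu\tau)$ and $B_y=T+\mu B$. So the left side is
\begin{align*}
-2\int(\tau_y+\mu\tau)\cdot B_y-\int S_y|B|^2
&=2\int r^2|\tau|^2+\int\big(2\mu_yB\cdot\tau+|B|^2\Psi\cdot\tau\big)\\
&=2\int r^2|\tau|^2+\frac12\int\big(|A|^2B\cdot\tau+|B|^2A\cdot\tau\big).
\end{align*}
By \eqref{comp}, the last integrand is $\frac12r^{-2}\p_y|AB|^2$. Integrate by parts.
\end{proof}

We measure the radiation by a function that vanishes on bubbles of both orientations:
\[
Z=(\p_y-m)^{-1}T=B+(\p_y-m)^{-1}\big((m-\mu)B\big).
\]
The functions $A,B,Z\in L^2$ depend continuously on $\bv\in\cH$ (see Section \ref{sec:lwp}). The differences $A-Z$, $B-Z$ and $\Psi-Z$ are $O(M^{1/2})$ in $H^1$, and
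\begin{equation}\label{AZ}
(\p_y-\mu)(B-Z)=(\mu-m)Z,\qquad(\p_y+\mu)(A-Z)=-(\mu+m)Z .
\end{equation}
Finally, set
\[
\cD(t)=\int r^{-2}\big(|Z|^2+|Z|^4+|AB|^2\big)\,dy .
\]

\section{Dispersive estimates for solutions of any energy}\label{sec:est}

For a time interval $I=[t_1,t_2]$ write $\tn f_p^p=\int_I\int r^{-2}|f|^p\,dy\,dt$. These norms are invariant under the scaling $(y,t)\mapsto(y+a,e^{2a}t)$. Convolution with a kernel $k$ has norm at most $\int|k|e^{2|y|/p}$ for them. Until Section \ref{sec:rad}, implicit constants depend only on $m$.

\begin{theorem}\label{apriori}
On any interval of existence, $\tn{AB}_2^2+\tn Z_2^2\lec M^{17}$ and $\int_I\cD\,dt\le C(M)$.
\end{theorem}

By Proposition \ref{lwp} and Fatou's lemma, it suffices to treat regular solutions.

\subsection{The truncated virial}

Let $K_0=C_0M^{15}$ and $K_1=C_1MK_0$, where first $C_1$ and then $C_0$ will be chosen large. For $K,\kappa\ge K_0$ define
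\begin{gather*}
F_K(\sigma)=K\arctan\frac\sigma K,\qquad G_K(\sigma)=\frac{\sigma-F_K(\sigma)}{\sigma^2},\qquad
\cM_K=\Im\int\bar BT-\langle G_K(D)T,T\rangle,\\
X(K)=\int_I\big\|K(K^2+D^2)^{-1/2}(T/r)\big\|_2^2\,dt,\qquad Z_\kappa=\kappa(\kappa^2+D^2)^{-1}T,\qquad
\Gamma=\int_{K_0}^\infty\tn{Z_\kappa}_4\frac{d\kappa}\kappa .
\end{gather*}
Substituting $T=Z_y-mZ$ and using \eqref{AZ}, we find
\begin{equation}\label{MK}
\cM_K=\big\langle(F_K-m^2G_K)(D)Z,Z\big\rangle-\Im\int(\mu+m)\overline{(B-Z)}\,Z .
\end{equation}
So $\cM_K$ is continuous on $\cH$, and $|\cM_K|\lec KM$.

\begin{lemma}\label{trunc}
If $C_1$ is large, then for $K\ge K_1$
\[
X(K)+\tn{AB}_2^2\lec|\cM_K(t_2)-\cM_K(t_1)|+K\Gamma^4 .
\]
\end{lemma}

\begin{proof}
Put $Y^K=-iG_K(D)T$ and $T^K=D^{-1}F_K(D)T$, so that $T=T^K+\p_yY^K$. Comparing symbols shows that
\[
T^K=K\int_K^\infty Z_\kappa\frac{d\kappa}\kappa,\qquad
Y^K=-2\int_K^\infty(\kappa-K)\p_y(\kappa^2+D^2)^{-1}Z_\kappa\frac{d\kappa}\kappa .
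\]
The kernel of $\p_y(\kappa^2+D^2)^{-1}$ has modulus $\frac12e^{-\kappa|y|}$. Also $r^{\mp1}\phi(D)r^{\pm1}=\phi(D\mp i)$, and both $F_K(\sigma-i)/(\sigma-i)$ and $KG_K(\sigma-i)$ are $O(K/(K+|\sigma|))$. Therefore, for $K\ge K_0$,
\begin{equation}\label{YT}
K\tn{Y^K}_4+\tn{T^K}_4\lec K\Gamma,\qquad K\tn{Y^K}_2+\tn{T^K}_2+K\tn{Z_K}_2\lec X(K)^{1/2}.
\end{equation}
The function $\Lambda^K=\Psi-Y^K$ satisfies $\p_y\Lambda^K=T^K-m\mu\nu$. Hence $\|\Lambda^K\|_2+K^{-1}\|\p_y\Lambda^K\|_2\lec M^{1/2}$ and $\|\Lambda^K\|_\infty^2\lec KM$. In particular
\begin{equation}\label{Psi}
|\Psi|^2\lec K_0M+|Y^{K_0}|^2 .
\end{equation}

Write $Y=Y^K$ and $\Lambda=\Lambda^K$. By \eqref{Teq},
\[
\frac d{dt}\langle G_K(D)T,T\rangle=2\Im\big\langle(D+i-F_K(D+i))(T/r),T/r\big\rangle-2\int r^{-2}\,\cU T\cdot Y .
\]
The term $2\|T/r\|_2^2$ cancels against Lemma \ref{virial}, and we are left with
\begin{equation}\label{dM}
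\frac{d\cM_K}{dt}=2\Im\big\langle F_K(D+i)(T/r),T/r\big\rangle+\frac12\int r^{-2}|AB|^2+2\int r^{-2}\,\cU T\cdot Y .
\end{equation}
The first term controls $X(K)$, because
\[
\Im F_K(\sigma+i)=\frac K4\log\frac{\sigma^2+(K+1)^2}{\sigma^2+(K-1)^2}\ge\frac{K^2}{\sigma^2+(K+1)^2}.
\]

In the last term of \eqref{dM} put $T=T^K+Y_y$. We have
\[
2\,\cU_0Y_y\cdot Y=\p_y(\cU_0Y\cdot Y)-(\p_y\cU_0)Y\cdot Y,\qquad dn(\Psi)Y_y\cdot Y=\p_y\Pi-\p_\Lambda\Pi\cdot\Lambda_y ,
\]
where $\Pi(\Lambda,Y)=n(\Lambda+Y)\cdot Y-\frac18|\Lambda+Y|^4+\frac18|\Lambda|^4$. This homogeneous quartic polynomial vanishes to second order at $Y=0$, and $|\Lambda_y|\lec1+|T^K|$. Integration by parts and \eqref{U} now give
\[
\Big|\int r^{-2}\,\cU T\cdot Y\Big|\lec\int r^{-2}\big(M+|\Psi|^2+|Y|^2\big)|Y|\big(|Y|+|T^K|\big).
\]
By \eqref{YT} and \eqref{Psi}, the time integral of the right side is $\lec K_0MK^{-1}X(K)+K\Gamma^4$. The first of these terms is absorbed when $C_1$ is large.
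\end{proof}

\subsection{A gain from one-dimensional dispersion}

Bernstein's inequality would give the next estimate with $\kappa$ in place of $\kappa^{4/5}$. We need a power less than one.

\begin{lemma}\label{gain}
If $\Gamma\le1$ and $\kappa\ge K_0$, then
\[
\tn{Z_\kappa}_4^4\lec M\kappa^{4/5}\tn{Z_\kappa}_2^2+M\kappa^{-4/5}\sup_{t\in I}\int_{r^2\ge|I|}|Z_\kappa|^2dy .
\]
\end{lemma}

\begin{proof}
By \eqref{evol}, $i\Psi_t=r^{-2}(-(\p_y-2)\p_y\Psi+g)$ with $g=r^2S\Psi-m(\p_y-2)(\mu\nu)$. By \eqref{S} and \eqref{Psi},
$|g|\lec K_0M(|\Psi|+|\nu|)+|Y^{K_0}|^3$. So $g=g_1+g_2$, where $\|g_1(t)\|_2\lec\kappa M^{3/2}$ and $\tn{g_2}_{4/3}\lec1$.

Let $\phi(\sigma)=i\kappa\sigma/(\kappa^2+\sigma^2)$ and $f=\phi(D)\Psi$. Then $\|Z_\kappa-f\|_\infty\lec\kappa^{-1}$. Both $f$ and $Z_\kappa$ are $O(M^{1/2})$ in $L^2$ and $O(\kappa M^{1/2})$ in $H^1$. Moreover
\[
ir^2f_t=-(\p_y-2)\p_yf-(\p_y-2)\p_y\big(\phi(D+2i)-\phi(D)\big)\Psi+\phi(D+2i)g .
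\]
The multiplier acting on $\Psi$ is $O(\kappa)$, and the kernel of $\phi(D+2i)$ is $O(\kappa e^{-(\kappa-2)|y|})$.

We estimate the contribution of each interval $[k,k+1]$, $k\in\mathbb Z$. Rescale it to $[0,1]$, so that $I$ has length $e^{-2k}|I|$. Take $\chi\in C_c^\infty(-1,2)$ equal to $1$ on $[0,1]$. As a function of $r\in\R$, $\chi f$ satisfies
\[
(i\p_t+\p_r^2)(\chi f)=O_{L^\infty_tL^2_r}(\kappa M^{3/2})+O_{L^{4/3}_{t,r}}(1).
\]
On a time interval $I'$ of length at most $h=\kappa^{-8/5}$, the right side is $O(\kappa^{-1/5})$ in $L^1_tL^2_r+L^{8/7}_tL^{4/3}_r$. Here we used $\kappa\ge M^4$. Put $a(t)=\|\chi Z_\kappa\|_{L^2(dr)}$. The Strichartz estimates on the line give
\[
\sup_{I'}a-\inf_{I'}a\le\epsilon:=C\kappa^{-1/5},\qquad \|\chi Z_\kappa\|_{L^4(I';L^\infty)}\lec M^{1/2}.
\]
We must bound $\int a^2\|\chi Z_\kappa\|_\infty^2dt$.

Suppose $e^{-2k}|I|\ge h$, and divide the time interval into intervals $I'$ of length between $h/2$ and $h$. If $\inf_{I'}a\le\epsilon$, then $\|\chi Z_\kappa\|_\infty^2\lec\epsilon\kappa M^{1/2}$ on $I'$. Otherwise $\sup_{I'}a\le2\inf_{I'}a$, and the integral over $I'$ is $\lec h^{1/2}M\cdot h^{-1}\int_{I'}a^2$. In both cases it is $\lec M\kappa^{4/5}\int_{I'}a^2$. These terms sum to the first term of the lemma.

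If $e^{-2k}|I|<h$, the integral is $\lec M(e^{-2k}|I|)^{1/2}\sup a^2$. Summing over such $k$ gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Suppose $\Gamma\le1$. Lemma \ref{trunc} gives $X(K)+\tn{AB}_2^2\lec KM$ for $K\ge K_1$. Since $X$ is increasing, $X(\kappa)\lec\kappa M^2$ for all $\kappa\ge K_0$. By \eqref{YT} and Lemma \ref{gain},
\begin{equation}\label{Z4}
\tn{Z_\kappa}_4^4\lec M^3\kappa^{-1/5}.
\end{equation}
Hence $\Gamma\lec M^{3/4}K_0^{-1/20}=C_0^{-1/20}$, and $\Gamma\le\frac12$ if $C_0$ is large. Because $\tn{Z_\kappa}_4\lec\kappa^{-1}\tn T_4$, the quantity $\Gamma$ is continuous in $t_2$ and vanishes for $t_2=t_1$. So $\Gamma\le\frac12$ always. The theorem follows from \eqref{YT} and the identity $Z=Y^{K_1}+(\p_y-m)^{-1}(T^{K_1}+mY^{K_1})$.
\end{proof}

The same inequalities show that $\int\cD$ is small when the truncated virials change little.

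\begin{proposition}\label{small}
Given $M$ and $\eta>0$, there are $K_2\ge K_1$ and $\eta'>0$ with the following property. If a solution on $I$ with $1+\cE<M$ satisfies
\[
|\cM_K(t_2)-\cM_K(t_1)|+\sup_{t\in I}\int_{r^2\ge|I|}|Z_K|^2dy\le\eta'\qquad\text{for }K_0\le K\le K_2,
\]
then $\int_I\cD\,dt\le\eta$.
\end{proposition}

\begin{proof}
By approximation we may assume that the solution is regular. Lemma \ref{trunc} gives $X(\kappa)\lec\kappa M(\eta'+\Gamma^4)$ for $K_0\le\kappa\le K_2$. Use Lemma \ref{gain} for these $\kappa$, and \eqref{Z4} for $\kappa>K_2$. This yields
\[
\Gamma\lec C_0^{-1/20}\big((\eta')^{1/4}+\Gamma\big)+M^{3/4}K_2^{-1/20}.
\]
So $\Gamma$ is as small as we please. By Lemma \ref{trunc} the same is true of $X(K_1)$ and $\tn{AB}_2$, and these three quantities control $\int_I\cD$.
\end{proof}

\subsection{The radiation}\label{sec:rad}

From here on, constants may depend on $M$. Let $H_k=r^{-2}(-\p_y^2+k^2)$ on $L^2_x$, with $k\ge1$. We use the following case of \cite[Theorem 3.1]{GKT}, which builds on \cite{BPST}. If $i\psi_t=H_k\psi+F_1+F_2$ and $(q,p)$ is admissible, then
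\begin{equation}\label{str}
\|\psi\|_{L^q_tL^p_x}+\|\psi/r\|_{L^2_{t,x}}\lec\|\psi(t_1)\|_{L^2_x}+\|F_1\|_{L^{4/3}_{t,x}}+\|rF_2\|_{L^2_{t,x}} .
\end{equation}

\begin{proposition}\label{rad}
On the maximal interval of existence, $\psi=Z/r$ solves $i\psi_t=H_{m-1}\psi+F_1+F_2$, where $\|F_1\|_{L^{4/3}_{t,x}}+\|rF_2\|_{L^2_{t,x}}\lec1$.
\end{proposition}

\begin{proof}
By weak compactness it suffices to treat regular solutions. The function $\Lambda=\Psi-Z$ is bounded, $|\Lambda_y|\lec1+|Z|$, and
\[
dn(\Psi)Z_y=\p_y\big(n(\Psi)-n(\Lambda)\big)-\big(dn(\Psi)-dn(\Lambda)\big)\Lambda_y .
\]
With \eqref{U} and $T=Z_y-mZ$, this shows that $(\cU-m^2)T=\p_yf_1+f_2$, where $|f_1|+|f_2|\lec|Z|+|Z|^3$. Applying $r^{-1}(\p_y-m)^{-1}$ to \eqref{Teq} gives
\[
i\psi_t=H_{m-1}\psi+r^{-3}(\p_y-m-2)^{-1}(\p_yf_1+f_2).
\]
Now use Theorem \ref{apriori}, together with $\|r^{-3}f\|_{L^{4/3}_{t,x}}=\tn f_{4/3}$ and $\|r^{-2}f\|_{L^2_{t,x}}=\tn f_2$.
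\end{proof}

Thus $\psi$ lies in all the spaces in \eqref{str}. For any free solution $\phi=e^{-itH_{m-1}}\phi_0$ and $t_2>t_1$,
\begin{equation}\label{dual}
|(\psi,\phi)(t_2)-(\psi,\phi)(t_1)|\lec\|\phi\|_{L^4_{t,x}(t>t_1)}+\|\phi/r\|_{L^2_{t,x}(t>t_1)} .
\end{equation}
The right side does not depend on $\bu$, and tends to zero as $t_1\to\infty$.

If the solution is global, there is $\psi_+\in L^2_x$ with $\|Z-Z^\fr\|_2\to0$, where $Z^\fr=re^{-itH_{m-1}}\psi_+$. Put $z^\fr=(\p_y+m)^{-1}Z^\fr$. Then $e^{im\theta}z^\fr$ is a free wave of energy $\pi\|\psi_+\|_{L^2_x}^2$, because $(\p_{x_1}-i\p_{x_2})(e^{im\theta}z^\fr)=e^{i(m-1)\theta}Z^\fr/r$.

The standard asymptotics of free waves read $Z^\fr=e^{ir^2/4t}\varphi(y-\log t)+o_{L^2}(1)$, for some $\varphi\in L^2$. Approximating $\varphi$ by test functions, we see that both $Z^\fr$ and its Fourier transform in $y$ escape to $+\infty$. So for each $L$,
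\begin{equation}\label{free}
\|Z^\fr\|_{L^2(y<L)}+\|Z^\fr\|_{H^{-1}}+\|z^\fr\|_2\to0\qquad(t\to\infty).
\end{equation}
Together with \eqref{MK}, this gives the following. For any sequence of profiles of bounded energy, and any $t_n\to\infty$,
\begin{equation}\label{Mlim}
\|Z-Z^\fr(t_n)\|_2\to0\quad\Longrightarrow\quad\cM_K\to\tfrac\pi2K\|\psi_+\|_{L^2_x}^2,\quad\|Z_K\|_2\to0,
\end{equation}
locally uniformly in $K$.

\section{The dynamics near a tower of harmonic maps}\label{sec:dyn}

\subsection{Splitting the solution}

For a tower \eqref{tower} put $y_j=\log s_j$ and $y_{J+1}=-\infty$. Fix also $y_0\in(y_1,\infty]$. Finite $y_0$ is needed only to exclude blow-up. Let
\[
\e_j=e^{-m(y_{j-1}-y_j)},\qquad x_j=\e_j/s_j^2\qquad(1\le j\le J),\qquad \e_{J+1}=0 .
\]
We say that $\bv$ is \emph{$\delta$-close} to the tower if $|\bv-\bQ|\le\delta$ on $(-\infty,y_0)$ and all $\e_j\le\delta$. For small $\delta$ this implies $J\lec M$.

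\begin{lemma}\label{close}
Let $\delta>0$.
\begin{enumerate}
\item There is $\eta=\eta(\delta,M)>0$ such that, if $\Tmax=\infty$ and $\int_t^\infty\cD\le\eta$, then $\bv(t)$ is $\delta$-close to a tower with $y_0=\infty$.
\item If $\Tmax<\infty$, there is $y_0\in\R$ such that $\bv(t)$ is $\delta$-close to a tower for $t$ near $\Tmax$. The scales of this tower tend to zero as $t\to\Tmax$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case take a sequence of solutions and times with $\int_{t_n}^\infty\cD\to0$, and any $a_n\in\R$. In the second take $t_n\to\Tmax$ and any $a_n\to-\infty$. Consider $\bv(y+a_n,t_n\pm e^{2a_n}t)$ for $0\le t\le1$, with the upper sign in the first case and the lower sign in the second.

These solutions are bounded in $L^\infty_tH^1_{\rm loc}$, with time derivatives bounded in $L^\infty_tH^{-1}_{\rm loc}$. So a subsequence converges locally uniformly to a weak solution. Also $\int_0^1\cD\to0$, and $r^2\bv_t=\Re(i(Z_y-mZ)\bar\bE)$ with $\bE$ bounded in $H^1_{\rm loc}$. Hence the limit is static, and has $T=0$. By \eqref{comp}, $\bar AB$ is then constant, and so zero. Since $A$ and $B$ solve linear ODEs, one of them vanishes identically. So the limit is a pole or a bubble.

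Each bubble carries energy $4\pi m$. Along a subsequence there is therefore a maximal finite family of centres $a_n$, with mutual distances tending to infinity, around which $\bv(t_n)$ converges to a bubble. By maximality $\bv(t_n)$ is near the poles far from these centres, and by continuity the orientations alternate. This proves the first statement. In the second case $\bv(t)$ also converges locally uniformly, as $t\to\Tmax$, to a profile of finite energy. Choose $y_0$ so that this profile is within $\delta/2$ of a pole on $(-\infty,y_0]$.
\end{proof}

In the rest of this section $\bv(t)$ is $\delta$-close to a tower on some time interval. We write $o(1)$ for quantities that tend to zero with $\delta$, uniformly. By continuity, $J$ and the $\iota_j$ are constant in time. Define
\begin{gather*}
\zeta_j=my_j+i\iota_j\alpha_j,\qquad \varpi_j=\sech m(y-y_j),\qquad \Theta_j=\int\varpi_j^2r^2=8s_j^2/\omega_m,\\
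\bff_j=(\p_{\Re\zeta_j}+i\p_{\Im\zeta_j})\bh_j,\qquad \bg_j=\bv-\bh_j .
\end{gather*}
The real and imaginary parts of $\bff_j$ are orthogonal and have length $\varpi_j$, and $\bh_j\times\bff_j=-i\bff_j$. Fix a nonzero $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$. By the implicit function theorem, an $o(1)$ change of $\zeta_j$ achieves
\begin{equation}\label{orth}
\int\chi(y-y_j)\,\bff_j\cdot\bg_j\,dy=0,
\end{equation}
and then $\zeta_j$ is $C^1$ in $t$. Put $m'=m-\frac12$ and $\cZ=|Z|+e^{-2|\cdot|}*|Z|$.

\begin{lemma}\label{pointwise}
For $y_{j+1}<y<y_{j-1}$,
\[
|\bg_j|+|\p_y\bg_j|\lec\cZ+e^{-m'(y_{j-1}-y)}+e^{-m'(y-y_{j+1})} .
\]
If $J=0$, then $|A|+|B|\lec\cZ+e^{-m(y_0-y)}$ for $y<y_0$.
\end{lemma}

\begin{proof}
Between consecutive points $y_i$, the function $\mu$ has one sign, except within distance $1$ of the ends. Also $\int(m-|\mu|)\le m\|\nu\|_2^2\lec1$. So on such an interval the homogeneous solutions of \eqref{AZ} are comparable to $e^{\pm my}$. We always integrate in the direction in which they decay, and use that $A-Z$ and $B-Z$ are bounded. This proves the claim for $J=0$.

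Now let $\iota_j=1$; for $\iota_j=-1$ use $A$ in place of $B$. For $B-Z$, the decaying direction is from $y_{j\pm1}$ towards $y_j$. Thus
\[
|B|\lec\cZ+e^{-m(y_{j-1}-y)}+e^{-m(y-y_{j+1})}\qquad\text{on }(y_{j+1},y_{j-1}).
\]
Drop the index $j$. We have $\bv_y=m(\hk-v_3\bv)+O(|B|)$ and $\bh_y=m(\hk-h_3\bh)$. Since $\bg\cdot\bv=-\bg\cdot\bh=\frac12|\bg|^2$,
\[
|\bg_y|\lec|\bg|+|B|,\qquad\p_y|\bg|=-\tfrac m2(v_3+h_3)|\bg|+O(|B|).
\]
Compare $\bv$ on $[y_j-1,y_j+1]$ with the bubble of the same orientation that equals $\bv$ at $y_j$. Gronwall's inequality and \eqref{orth} give $|\bg(y_j)|\lec\int_{y_j-1}^{y_j+1}|B|$. Integrating the equation for $|\bg|$ outwards from $y_j$ then gives $|\bg|\lec e^{-m|\cdot|}*(|B|1_{(y_{j+1},y_{j-1})})$. The lemma follows.
\end{proof}

We record two consequences. First suppose $y_0=\infty$. Let $\cT(y)=\sum_{i\ne j}e^{-m'|y-y_i|}$, where $y_j$ is the centre nearest to $y$. Then
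\begin{equation}\label{vQ}
|\bv-\bQ|+|\p_y(\bv-\bQ)|\lec\cZ+\cT,\qquad \|r^{-2/q}\cT\|_p^q\lec\sum_{j\ge2}x_j\e_j^{1/(2m)}\quad(2\le p,q<\infty).
\end{equation}
For the second bound, note that $r^{-2/q}\cT$ decays exponentially away from the points $r^2=s_js_{j-1}$, where $\cT\sim\e_j^{m'/(2m)}$.

Second, for fixed $j$, define
\[
\cQ_0=s_j^{-2}\int\varpi_j\big(|\bg_j|^2+|\p_y\bg_j|^2\big),\qquad
\cQ=s_j^{-2}\int\frac{\varpi_j}{(1+r/s_j)^{1/2}}\big(|\bg_j|^2+|\p_y\bg_j|^2\big).
\]
Use Lemma \ref{pointwise} on $(y_{j+1},y_{j-1})$, and the bounds $|\bg_j|\le2$, $\|\p_y\bg_j\|_2\lec1$ elsewhere. This gives
\begin{equation}\label{Q}
\cQ\lec\Err_j:=\cD+o(1)x_j+\e_{j+1}/s_j^2,\qquad\cQ_0\lec x_j+\Err_j .
\end{equation}

\subsection{The parameter equations}

\begin{lemma}\label{mod}
There are corrected parameters $\hat\zeta_j=\zeta_j+o(1)$, which are continuous functions of $\bv(t)$ and $C^1$ in $t$, such that $|\hat\zeta_1'|\lec x_1+\Err_1$ and
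\begin{equation}\label{modeq}
\hat\zeta_j'=im\omega_m\,s_j^{-2}e^{\bar\zeta_j-\zeta_{j-1}}+O(\Err_j),\qquad2\le j\le J .
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $j$. After a half-turn we may assume $\iota=1$.

{\bf Step 1.} Let $\mathcal L=\p_y^2+m^2R^2$, so that $(\mathcal L+2m^2\varpi^2)\bh=0$. Then
\begin{equation}\label{geq}
r^2\bv_t=\bh\times(\mathcal L+2m^2\varpi^2)\bg+\p_y(\bg\times\bg_y)+m^2\bg\times R^2\bg .
\end{equation}
Differentiating \eqref{orth} in time gives
\begin{equation}\label{rough}
|\zeta'|\lec s^{-2}\|\bg\|_{L^2(y_j-1,y_j+1)}\lec s^{-1}\cQ^{1/2}.
\end{equation}
We have $(\mathcal L+2m^2\varpi^2)\bff=-2m^2(\p_{\Re\zeta}\varpi^2)\bh$ and $\bg\cdot\bh=-\frac12|\bg|^2$. So \eqref{geq} gives $r^2\bff\cdot\bv_t=\p_y\cF+\cN$, where
\begin{align*}
\cF&=i(\bff\cdot\bg_y-\bff_y\cdot\bg)+\bff\cdot(\bg\times\bg_y),\\
\cN&=im^2(\p_{\Re\zeta}\varpi^2)|\bg|^2-\bff_y\cdot(\bg\times\bg_y)+m^2\bff\cdot(\bg\times R^2\bg).
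\end{align*}
Note that $|\cF|\lec\varpi(|\bg|+|\bg_y|)$ and $|\cN|\lec\varpi|\bg|(|\bg|+|\bg_y|)$.

For $r\ge s$ we have $\bff=\bff_\infty+O(\varpi^2)$, with $\bff_\infty=2r^{-m}e^{\bar\zeta}(1,i,0)$. Let $\ell(w)=\bar w-\frac2m\Re w$. The derivative $\p_w$ with respect to $\zeta$ in the direction $w$ then satisfies
\begin{equation}\label{tail}
|(\p_w-\ell(w))(\bff/\Theta)|\lec|w|\,s^{-2}\varpi\min\big(1,(s/r)^m\big),
\end{equation}
and the same holds for $\bff_y$.

{\bf Step 2.} Define
\[
p=\Theta^{-1}r^2\bff\cdot\bg,\qquad P(y)=\int_{-\infty}^yp,\qquad\hat\zeta=\zeta+P(\infty)+\int\ell(P)p .
\]
Since $m\ge3$, we have $|p|\lec\varpi^{1/3}|\bg|$. So $\int|p|=o(1)$ and $\hat\zeta=\zeta+o(1)$. Put $F=\zeta'+P_t-\ell(\zeta')P$. By Step 1,
\begin{equation}\label{F}
F=\Theta^{-1}\Big(\cF+\int_{-\infty}^y\cN+\zeta'\int_y^\infty\varpi^2r^2\Big)+F_0,\qquad F_0=\int_{-\infty}^yr^2\bg\cdot(\p_t-\ell(\zeta'))\frac\bff\Theta .
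\end{equation}
Write $F(\infty)=\Theta^{-1}\int\cN+F_0(\infty)$. Now differentiate $\hat\zeta$, substitute $P_t=F-\zeta'+\ell(\zeta')P$ and $p_t=F_y+\ell(\zeta')p$, and integrate by parts. The term $\ell(\zeta')P(\infty)$ cancels, and we get
\begin{equation}\label{exact}
\hat\zeta'=\big(1+\ell(P(\infty))\big)F(\infty)+\int\big(\ell(F)p-\ell(p)F\big)+\int\big(\ell(\ell(\zeta')P)+\ell(\zeta')\ell(P)\big)p .
\end{equation}
This is valid for solutions in $\cH$, since $p\in C_tH^1\cap C^1_tH^{-1}$ with exponential decay in $y$.

By Cauchy--Schwarz, $\int\varpi^{2/3}|\bg|\lec s\cQ^{1/2}$. By \eqref{tail}, $|F_0|\lec|\zeta'|\int\varpi|\bg|$. Since $|p|\lec\varpi|\bg|$ for $r\le s$, we also have
\[
\int|P||p|\lec\int\varpi^{2/3}|\bg|,\qquad |p|\,\Theta^{-1}\!\int_y^\infty\varpi^2r^2\lec\varpi|\bg|,\qquad\Theta^{-1}\!\int|p||\cF|\lec\cQ .
\]
With \eqref{rough}, these bounds give
\begin{equation}\label{hatz}
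\hat\zeta'=\Theta^{-1}\int\cN+O(\cQ)+o(1)\cQ_0 .
\end{equation}
By \eqref{Q}, this settles the case $j=1$.

{\bf Step 3.} For $j\ge2$ it remains to show that
\begin{equation}\label{intN}
\int\cN=8im\,e^{\bar\zeta_j-\zeta_{j-1}}+s^2O(\Err_j).
\end{equation}
Fix $L$ large. As in \eqref{Q}, the region $|y-y_{j-1}|>L$ contributes $O(s^2\cD+\e_{j+1}+e^{-L}\e_j)$.

On $|y-y_{j-1}|\le L$, the function $\bg$ is uniformly within $o(1)$ of $\bg_\infty=\bh_{j-1}-\hk$, its derivative is bounded in $L^2$, and $\cN$ is affine in $\bg_y$. So, with an error $o(\e_j)$ in the integral, we may replace $(\bff,\bg)$ by $(\bff_\infty,\bg_\infty)$ and drop the first term of $\cN$. Call the resulting expressions $\cF_\infty$ and $\cN_\infty$.

Step 1, applied to the static solution $\bh_{j-1}$ with $\hk$ in place of $\bh$, gives $\p_y\cF_\infty+\cN_\infty=0$. Finally $\cF_\infty(+\infty)=0$ and $\cF_\infty(-\infty)=8im\,e^{\bar\zeta_j-\zeta_{j-1}}$, because $(1,i,0)\cdot\bg_\infty\sim2r^me^{-\zeta_{j-1}}$ as $r\to0$. Since $L$ was arbitrary, \eqref{intN} follows.
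\end{proof}

\section{Asymptotics of an arbitrary solution}\label{sec:asym}

Here we prove Theorem \ref{asym}. In Steps 1--3 we compute $s_j,\e_j,x_j$ from $\hat\zeta_j$ and drop the hat. This changes them by factors $1+o(1)$. With $\vartheta_j=\Im(\zeta_j+\zeta_{j-1})=\iota_j(\alpha_j-\alpha_{j-1})$, equation \eqref{modeq} becomes
\begin{equation}\label{ode}
\zeta_j'=m\omega_mx_j(\sin\vartheta_j+i\cos\vartheta_j)+O(\Err_j).
\end{equation}

{\bf Step 1: the effect of inner bubbles is integrable.} Apply Lemma \ref{close} with a small $\delta$, on an interval $[t_0,\Tmax)$. The function $d=\cD+x_1$ is integrable there. Indeed $x_1=0$ if $\Tmax=\infty$, and otherwise $x_1=s_1^{m-2}e^{-my_0}$ is bounded.

Let $a=2/m$. For $j\ge2$ put $w_j=\e_j/s_{j-1}^2=x_j\e_j^a$, so that $\Err_j=\cD+o(1)x_j+w_{j+1}$. By \eqref{ode},
\[
(\e_j^a\sin\vartheta_j)'=m\omega_mw_j(a\sin^2\vartheta_j+\cos^2\vartheta_j)+\e_j^a\,O(\Err_j+\Err_{j-1}+x_{j-1}).
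\]
For $j\ge3$, Young's inequality $\e_j^a\e_{j-1}\le\eta\e_{j-1}^{1+a}+C_\eta\e_j^{1+a}$ shows that $\e_j^ax_{j-1}=o(w_{j-1}+w_j)$. Summing over $j$, we get $(\sum\e_j^a\sin\vartheta_j)'\ge c\sum w_j-Cd$. Hence
\begin{equation}\label{wint}
\sum_{j\ge2}\int_{t_0}^{\Tmax}w_j\,dt\lec o(1)+\int_{t_0}^{\Tmax}d\,dt .
\end{equation}
In particular $\zeta_1'$ is integrable, and $\zeta_1$ has a finite limit.

{\bf Step 2: global existence.} Suppose $\Tmax<\infty$. If $J\ge1$, then $s_1\to0$ by Lemma \ref{close}, which contradicts Step 1. If $J=0$, Lemma \ref{pointwise} and the general bound $|A|+|B|\lec1+|Z|$ give $\|\nabla\bu\|_{L^4_x}^4\lec\cD+e^{-2y_0}$. This contradicts Proposition \ref{lwp} and Theorem \ref{apriori}. So $\Tmax=\infty$, and $\iota_1=1$.

{\bf Step 3: scales and angles.} In this step $o(1)$ tends to zero with $\int_t^\infty\cD$, uniformly for bounded energy. By Step 1, $\zeta_1(t)=\zeta_1(\infty)+o(1)$. We prove the third statement of the theorem by induction on $j$, together with the uniform bound
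\begin{equation}\label{unif}
\alpha_j(t)=\alpha_j^+ +o(1).
\end{equation}
Add to $\zeta_j$ the integral over $[t,\infty)$ of the $O(\cD+w_{j+1})$ part of its error. By \eqref{wint} this is an $o(1)$ change. Also replace $\alpha_{j-1}$ by its limit in $\vartheta_j$. In the time variable defined by $d\sigma=m\omega_mx_j\,dt$, we obtain
\[
\frac{d\vartheta_j}{d\sigma}=\cos\vartheta_j+o(1),\qquad m\frac{d\log s_j}{d\sigma}=\sin\vartheta_j+o(1).
\]
Since $s_j/s_1\to0$, we have $s_j\to0$, and therefore $\sigma\to\infty$. Eventually $\vartheta_j$ can cross a level $c$ with $\cos c\ne0$ only in the direction of $\cos c$. So $\vartheta_j$ is bounded and converges, necessarily to a zero of the cosine. As $s_j\to0$, the limit is $-\pi/2$ modulo $2\pi$.

Once the error is smaller than $\sin\eta$, the levels $-\pi/2\pm\eta$ can be crossed only away from $-\pi/2$. So $\vartheta_j$ must already lie between them. This proves \eqref{unif}. Finally,
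\[
(s_j^{2-m})'=(m-2)\omega_m(1+o(1))s_{j-1}^{-m},\qquad(m-2)\gamma_j=1+m\gamma_{j-1},
\]
and integration gives the stated behaviour of $s_j$. In particular $tx_j\to\gamma_j/\omega_m$.

{\bf Step 4: space-time bounds.} Let $\bQ(t)$ be the tower defined by \eqref{orth} for $t\ge t_0$, and let it be constant for $t\le t_0$. For $t\ge t_0$, \eqref{vQ} gives
\[
\|\nabla[\bu-e^{m\theta R}\bQ]\|_{L^p_x}\lec\|\psi\|_{L^p_x}+\|r^{-2/q}\cT\|_p .
\]
The first term is in $L^q_t$ by Proposition \ref{rad}. So is the second, since $x_j\lec1/t$ and $\e_j$ decays like a power of $t$. Proposition \ref{lwp} covers $[0,t_0]$.

{\bf Step 5: scattering.} We know that $\bv-\bQ\to0$ uniformly and that $y_1$ is bounded. So \eqref{free} gives $\|(m-\mu)Z\|_2\to0$. By \eqref{AZ} and \eqref{free},
\[
(\p_y-\mu)(B-Z)\to0,\qquad(\p_y+\mu)(A-Z+2mz^\fr)\to0\qquad\text{in }L^2 .
\]
Integrating as in Lemma \ref{pointwise}, we get $|A-Z|+|B-Z|\lec\sum\varpi_j+o_{L^2}(1)$. Thus, outside the $L$-neighbourhoods of the centres, $\nu$ and $\Psi-\p_yz^\fr$ are $O(e^{-L})+o(1)$ in $L^2$.

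By \eqref{frame} below, $\bE=(1,i,0)+O(e^{-L})+o(1)$ for $y>y_1+L$, and for all $y$ if $J=0$. For $y<y_1+L$, $z^\fr\to0$ in $H^1$. So $\bv-\bQ-z^\fr$ is $O(e^{-L})+o(1)$ in $H^1$ outside those neighbourhoods.

Inside them, $Z\to0$ in $L^2$, while $\Psi-Z$ and $\bE$ are bounded in $H^1$. Hence $\bv_y=\Re(\Psi\bar\bE)$ is precompact in $L^2$ after recentring, and $\bv-\bQ\to0$ in $H^1$ there. Letting $L\to\infty$ proves the second statement of the theorem. Its energy identity reads
\begin{equation}\label{energy}
\cE=4\pi mJ+\pi\|\psi_+\|_{L^2_x}^2 .
\end{equation}
This completes the proof of Theorem \ref{asym}. \qed

\section{The instability of towers}\label{sec:inst}

We now prove Theorem \ref{strata}. By \eqref{dual}, $(\psi_+,\phi_0)$ is a locally uniform limit of continuous functions of the data. So $\psi_+$ is weakly continuous, and its norm is lower semicontinuous. By \eqref{energy}, $J$ is upper semicontinuous.

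For the rest of the section fix a solution $\bv^*$ with $J\ge2$ bubbles. Let $\cE^*$ be its energy, and let $\psi_+,Z^\fr,z^\fr$ describe its radiation. Let $\bQ^*(t)$ be the tower with the exact scales $s_j^*=s_j^+t^{-\gamma_j}$ and angles $\alpha_j^+$, and write $y_j^*,\zeta_j^*$ for its parameters. We consider only solutions with $\cE\le\cE^*+1$. Call such a solution \emph{trapped} on a time interval if $\|\bv-\bQ^*\|_\infty\le\delta$ there.

\subsection{The linearized flow}

Consider a smooth family of regular solutions, and denote by a dot the derivative in a parameter. Let $\xi=\dot\bv\cdot\bE$ and $\varphi_j=\Theta_j^{-1/2}\varpi_j$. Define
\begin{gather*}
\xi_j=(\xi,\varphi_j),\qquad\xi^\perp=\xi-\sum_j\xi_j\varphi_j,\qquad a_j=\Theta_j^{1/2}\dot{\hat\zeta}_j,\\
\mathfrak a^2=\sum_{j\ge2}(\Im a_j)^2,\qquad\mathfrak n^2=\|\xi^\perp\|_{L^2_x}^2+|a_1|^2+\sum_{j\ge2}(\Re a_j)^2 .
\end{gather*}
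Thus $\mathfrak a$ measures the rotation of the inner bubbles, and $\mathfrak n$ measures everything else.

\begin{proposition}\label{cone}
There is $\rho>1$ such that the following holds for $\delta$ small and $t_1$ large. Suppose the solution is trapped on $W=[t_1,\rho t_1]$ and $\int_W\cD\le\delta$. If $\mathfrak a(t_1)\ge\mathfrak n(t_1)$, then
\[
\mathfrak a(\rho t_1)\ge\mathfrak n(\rho t_1)\qquad\text{and}\qquad\mathfrak a(\rho t_1)\ge\mathfrak a(t_1).
\]
\end{proposition}

We need the following estimate, which is proved in Section \ref{sec:linear}.

\begin{lemma}\label{linear}
Let $y_1>\dots>y_J$ be independent of time, with sufficiently large gaps. Let $H=H_m-2m^2r^{-2}\sum_j\varpi_j^2$. If $i\phi_t=H\phi+F_1+F_2$ on $[t_1,t_2]$, then
\[
\|\phi\|_{L^4_{t,x}}+\|\phi/r\|_{L^2_{t,x}}\lec\|\phi(t_1)\|_{L^2_x}+\|F_1\|_{L^{4/3}_{t,x}}+\|rF_2\|_{L^2_{t,x}}+\sum_js_j^{-1}\|(\phi,\varphi_j)\|_{L^2_t},
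\]
with a constant depending only on $m$ and $J$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{cone}]
Here $o(1)$ refers to the limit $\delta\to0$, $t_1\to\infty$. Put $\Xi=\sup_W\|\xi\|_{L^2_x}$. On $W$ we have $x_j\lec1/t$. So by \eqref{Q} and \eqref{intN}, for each $j$,
\begin{equation}\label{win}
\int_W\cQ\,dt=o(1),\qquad\int_W\cQ_0\,dt\lec1,\qquad\int_W\Big|\Theta_j^{-1}\!\int\cN\,dy+\frac{m\gamma_j}t\Big|\,dt=o(1).
\end{equation}

{\bf Step 1: the dispersive part.} Write \eqref{lin} as $i\xi_t=H(t)\xi+\cW\xi$. Here $H(t)$ is the operator of Lemma \ref{linear} with centres $y_j(t)$, and $\cW$ is a real linear multiplication operator. Since $\mu^2-|\Psi|^2=m^2-|\bv_y|^2-m^2|R\bv|^2$, estimate \eqref{vQ} gives
\[
r^2|\cW|\lec|AB|+|N|+\cZ+\cZ^2+\cT .
\]
By \eqref{S}, \eqref{vQ} and \eqref{rough}, the function
\[
\varrho(t)=\|\cW\|_{L^2_x}+\sum_j\big(|s_j'|+\e_j/s_j\big)
\]
is therefore $o(1)$ in $L^2(W)$.

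From $H\varphi_j=-2m^2r^{-2}\sum_{i\ne j}\varpi_i^2\varphi_j$ we get $\|rH\varphi_j\|_{L^2_x}+s_j\|H\varphi_j\|_{L^2_x}\lec\varrho$. It follows that $s_j|\xi_j'|\lec\varrho\,\Xi$. Also $\|r\varphi_j\|_\infty\lec1$, and $\|r\varphi_j\|_{L^2_x}\lec s_j$ because $m\ge3$. Hence
\[
i\xi^\perp_t=H\xi^\perp+\cW\xi^\perp+F,\qquad F=\sum_j(H+\cW-i\p_t)(\xi_j\varphi_j),\qquad\|rF\|_{L^2_{t,x}}=o(\Xi).
\]
For $i<j$ we have $(\varphi_i,\varphi_j)\lec(s_j/s_i)^{m-1}\le s_js_{j-1}x_j$. So for all $j$, $s_j^{-1}|(\xi^\perp,\varphi_j)|\lec s_1\Xi/t$, which is $o(\Xi)$ in $L^2(W)$.

Apply Lemma \ref{linear} with the centres frozen at time $t_1$. Freezing costs $O(\rho-1+o(1))\|\xi^\perp/r\|_{L^2_{t,x}}$. We fix $\rho$ close enough to $1$ to absorb this. The term $\cW\xi^\perp$ is absorbed in $L^{4/3}_{t,x}$. We obtain the first of the bounds
\begin{equation}\label{perp}
\|\xi^\perp\|_{L^4_{t,x}}+\|\xi^\perp/r\|_{L^2_{t,x}}\lec\Xi,\qquad\|\xi^\perp(t)\|_{L^2_x}^2=\|\xi^\perp(t_1)\|_{L^2_x}^2+o(\Xi^2).
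\end{equation}
The second follows from the first, because $H(t)$ is self-adjoint.

{\bf Step 2: the variation of $\bg_j$.} Fix $j$ and drop the index where possible. Let
\[
w=\varpi(1+r^2/s^2),\qquad G^2=\int w|\dot\bg|^2 .
\]
We have $w\lec\min(1,r^2/s^2)$. So differentiating \eqref{orth} gives $s|\dot\zeta|+sG\lec\|\xi\|_{L^2_x}$. We claim that
\begin{equation}\label{G}
\int_WG^2dt\lec\Xi^2 .
\end{equation}
The field $\bE_h=\bff/\varpi$ is a parallel frame along $\bh$, oriented like $\bE$. Let $c(y)=\frac12\bE\cdot\bar\bE_h$. Then $\bE=c\bE_h+O(|\bg|)$. Also $|c_y|\lec|\bg|(|\bv_y|+|\bh_y|)$, because $\bE\cdot\bh$ and $\bE_h\cdot\bv$ are $O(|\bg|)$. Thus
\begin{equation}\label{frames}
|\bE-c(y_j)\bE_h|(y)\lec|\bg(y)|+\Big|\int_{y_j}^y|\bg|^2\Big|^{1/2}.
\end{equation}
Insert this in $\dot\bv=\Re(\xi\bar\bE)$. We find $\dot\bv=\Re(\lambda\bar\bff)+\mathbf X$, where $\lambda\in\C$ does not depend on $y$, and
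\[
\int w|\mathbf X|^2\lec\|\xi^\perp\|_2^2+\Xi^2\Big(\cQ+\sum_{i\ne j}\frac{w(y_i)}{s_i^2}\Big)\lec\|\xi^\perp\|_2^2+\Xi^2\Big(\cQ+\frac1t\Big).
\]
Here we used $w(y_i)/s_i^2\lec x_{\max(i,j)}$. Now $\dot\bg=\Re((\lambda-\dot\zeta)\bar\bff)+\mathbf X$, and the derivative of \eqref{orth} gives $|\lambda-\dot\zeta|^2\lec\int w|\mathbf X|^2+\Xi^2\cQ$. Since $\|\xi^\perp\|_2=\|\xi^\perp/r\|_{L^2_x}$, the claim follows from \eqref{perp}.

Next, $\dot p=\Theta^{-1}r^2\bff\cdot\dot\bg+O(|\dot\zeta|w|\bg|)$, with $\int w|\dot\bg|\lec G$ and $\int w|\bg|=o(1)$. So the definition of $\hat\zeta$ gives
\begin{equation}\label{dothat}
\dot{\hat\zeta}=\dot\zeta+O(G)+o(|\dot\zeta|),\qquad a_j=\Theta^{-1/2}\int r^2\bff\cdot\dot\bv+o(\|\xi\|_{L^2_x}).
\end{equation}
By \eqref{frames}, $|a_j|=|\xi_j|+o(\|\xi\|_{L^2_x})$. Hence
\begin{equation}\label{norm}
\mathfrak a^2+\mathfrak n^2=(1+o(1))\|\xi\|_{L^2_x}^2 .
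\end{equation}

{\bf Step 3: the variation of the parameter equation.} We claim that
\begin{equation}\label{var}
\Big|(\dot{\hat\zeta})'-\ell(\dot\zeta)\Theta^{-1}\!\int\cN\Big|\lec|\dot\zeta|\big(\cQ+o(1)\cQ_0\big)+s^{-1}G\big(\cQ^{1/2}+o(1)\cQ_0^{1/2}\big).
\end{equation}
Insert \eqref{F} in \eqref{exact}. The result is a finite sum of multilinear expressions in $\bg$ and $\zeta'$, with coefficients depending on $\zeta$. We go through the places where the dot can fall.
\begin{itemize}
\item \emph{On a coefficient.} By \eqref{tail}, the term $\Theta^{-1}\int\cN$ gives $\ell(\dot\zeta)\Theta^{-1}\int\cN+O(|\dot\zeta|\cQ)$. The other terms keep the bounds that led to \eqref{hatz}, multiplied by $|\dot\zeta|$.
\item \emph{On $\zeta'$.} This factor occurs linearly, always multiplied by $O(\int\varpi^{2/3}|\bg|)=O(s\cQ^{1/2})$. Differentiate the relation behind \eqref{rough}, and integrate by parts to remove derivatives from $\dot\bg$. This gives $|\dot\zeta'|\lec|\dot\zeta|s^{-1}\cQ^{1/2}+s^{-2}G$, which is acceptable.
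\item \emph{On $\bg$, in a term containing $\zeta'$.} The result is $\lec|\zeta'|\int w|\dot\bg|\lec s^{-1}G\cQ^{1/2}$.
\item \emph{On $\bg$, in $\cN$ or in a product of $p$ and $\cF$.} Integrate by parts to remove the derivative from $\dot\bg_y$, using $|p|+|p_y|\lec w(|\bg|+|\bg_y|)$. All resulting terms, including the boundary term of $\int_{-\infty}^y\cN$, are
\[
\lec s^{-2}\int\varpi|\dot\bg|(|\bg|+|\bg_y|)\lec s^{-1}G\cQ^{1/2},
\]
because $\varpi^2/w\lec\varpi(1+r/s)^{-1/2}$.
\item \emph{On $\bg$, in a factor $p$ that multiplies an integral of $\cN$.} The result is $\lec Gs^{-2}\int|\cN|\lec s^{-1}G\cQ_0^{1/2}(\int\varpi|\bg|^2)^{1/2}$. The last factor is $o(1)$.
\end{itemize}
This proves \eqref{var}.

{\bf Step 4: conclusion.} By \eqref{win} and \eqref{G}, the right side of \eqref{var} is $o(\Xi/s)$ in $L^1(W)$. So is $G/t$. By \eqref{win} and \eqref{dothat}, we therefore have $(\dot{\hat\zeta}_j)'=-m\gamma_jt^{-1}\ell(\dot{\hat\zeta}_j)$ up to an error of that size. Since $s_j=(1+o(1))s_j^+t^{-\gamma_j}$, it follows that on $W$
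\[
a_j(t)=(t/t_1)^{-(m-1)\gamma_j}\Re a_j(t_1)+i(t/t_1)^{(m-1)\gamma_j}\Im a_j(t_1)+o(\Xi).
\]
Together with \eqref{perp} and \eqref{norm}, this gives $\Xi\lec\mathfrak a(t_1)+\mathfrak n(t_1)$, and
\[
\mathfrak n(\rho t_1)\le\mathfrak n(t_1)+o(\Xi),\qquad\mathfrak a(\rho t_1)\ge\rho^{(m-1)\gamma_2}\mathfrak a(t_1)-o(\Xi).
\]
The proposition follows.
\end{proof}

\subsection{Trapped solutions}

Now fix $\delta$ small. Call a solution \emph{$\eta$-prepared} at time $t_0$ if $\|\bv(t_0)-\bQ-z^\fr(t_0)\|_{H^1}\le\eta$, where $\bQ$ is obtained from $\bQ^*(t_0)$ by changing the angles $\alpha_2,\dots,\alpha_J$. For the rest of the section, $o(1)$ refers to the limit $\eta\to0$, $t_0\to\infty$, with $\delta$ fixed.

\begin{lemma}\label{trap}
Suppose a prepared solution is trapped on $[t_0,t_1]$. Then $\int_{t_0}^{t_1}\cD=o(1)$, and $\bv(t)$ is $o(1)$-close to a tower on $[t_0,t_1]$. Both bounds are uniform in $t_1$.
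\end{lemma}

\begin{proof}
We have $\cE=\cE^*+o(1)$. By \eqref{free} and \eqref{frame}, $\langle\Psi,Z^\fr\rangle=\|\psi_+\|_{L^2_x}^2+o(1)$ at time $t_0$. Since $\Psi-Z$ is bounded in $H^1$, we have $\langle\Psi,Z^\fr\rangle=\langle Z,Z^\fr\rangle+o(1)$. By \eqref{dual}, the latter changes by $o(1)$ on $[t_0,\infty)$. So \eqref{energy}, applied to $\bv^*$, gives
\begin{equation}\label{budget}
\pi\|\Psi-Z^\fr\|_2^2+\pi m^2\|\nu\|_2^2=4\pi mJ+o(1),\qquad t\ge t_0 .
\end{equation}

Take a sequence of such solutions with $\eta\to0$ and $t_0\to\infty$, and any times $t\in[t_0,t_1]$. Around each $y_j^*(t)$, a subsequence of the profiles converges weakly in $H^1_{\rm loc}$. The limit is within $\delta$ of a bubble. So it joins opposite poles, and has energy at least $4\pi m$. By \eqref{free}, $Z^\fr$ does not contribute in these regions.

Thus \eqref{budget} forces three things. Each limit is a bubble, the convergence is strong in $H^1_{\rm loc}$, and $\Psi-Z^\fr$ and $\nu$ are small in $L^2$ away from the centres. Since $\nu$ is bounded in $H^1$, it is also uniformly small there. So $\bv(t)$ is $o(1)$-close to a tower.

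It also follows that $T=\Psi_y+m\mu\nu=\p_yZ^\fr+o(1)$ in $H^{-1}$. Hence $\|Z-Z^\fr\|_2=o(1)$, uniformly on $[t_0,t_1]$. By \eqref{Mlim}, Proposition \ref{small} applies.
\end{proof}

For such a solution let $d_j=\hat\zeta_j-\zeta_j^*$. Then $|d|\lec\delta$ and $\|\bv-\bQ^*\|_\infty\lec|d|+o(1)$. Since $\e_2\lec t^{-m/(m-2)}$, Lemmas \ref{mod} and \ref{trap} give $d_1=o(1)$. Expanding \eqref{modeq} around $\zeta^*$ gives, for $j\ge2$,
\[
d_j'=\frac{m\gamma_j}t\big(d_{j-1}-\ell(d_j)+O(\delta^2)+o(1)\big)+O(\cD).
\]
The real parts solve a triangular system with negative diagonal, and start from $o(1)$. So $\Re d=O(\delta^2)+o(1)$ throughout. The vector $b=(\Im d_2,\dots,\Im d_J)$ satisfies
\begin{equation}\label{b}
b(t)=(t/t')^{\mathbb A}b(t')+O(\delta^2)+o(1),\qquad t'\le t\le\rho t',
\end{equation}
where $\mathbb A$ is a triangular matrix with diagonal entries $m\gamma_j>0$.

Choose a Euclidean norm on $\R^{J-1}$ in which $\rho^{\mathbb A}$ is strictly expanding. Let $\cB$ be the closed ball of radius $\delta^{3/2}$, and from now on let $t_n=\rho^nt_0$. If $\delta$ is small, and then $\eta$ is small and $t_0$ is large, every prepared solution has the following two properties.
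\begin{itemize}
\item[(a)] If $b(t_k)\in\cB$ for $0\le k\le n$, then it is trapped on $[t_0,t_{n+1}]$.
\item[(b)] If it is trapped on $[t_0,\infty)$, then $b(t_n)\in\frac12\cB$ for all $n$.
\end{itemize}
Property (a) follows by continuity, since the bound $\delta$ improves to $O(\delta^{3/2})$. Property (b) holds because $|b(t_n)|$ would otherwise grow geometrically.

\subsection{Proof of Theorem \ref{strata}}

The flow to time $t_0$ is a homeomorphism of $\cH$ that preserves $\cS_J$. So it suffices to describe $\cS_J$ near $\bv^*(t_0)$, and we prescribe data at time $t_0$.

Let $\chi_j$ be a smooth cutoff, equal to $1$ for $|y-y_j^*(t_0)|\le L$ and to $0$ for $|y-y_j^*(t_0)|\ge L+1$. For $c\in\R^{J-1}$ put
\[
\mathcal R_c\bv=\exp\Big(\sum_{j\ge2}\iota_jc_j\chi_j(y)R\Big)\bv .
\]
Choose $L$ large, then $t_0$ large, and then a small neighbourhood $\mathcal O$ of $\bv^*(t_0)$. By Theorem \ref{asym}, for $\bv\in\mathcal O$ and $c\in2\cB$ the data $\mathcal R_c\bv$ are $\eta$-prepared, and $b(t_0)=c+o(1)$. The derivative of $\mathcal R_c\bv$ in $c_j$ differs from $\Im\bff_j$ by an arbitrarily small multiple of $s_j$ in $L^2_x$. So by \eqref{dothat} and \eqref{norm}, every variation $\dot c$ satisfies
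\begin{equation}\label{init}
\mathfrak a(t_0)\ge\mathfrak n(t_0),\qquad\mathfrak a(t_0)\gtrsim s_J^*(t_0)|\dot c| .
\end{equation}

{\bf Step 1: regular data.} Let $\bv\in\mathcal O$ be regular. Write $\beta_n(c)=b(t_n)$ for the solution with data $\mathcal R_c\bv$. Put $\Omega_{-1}=2\cB$ and $\Omega_n=\{c\in\Omega_{n-1}:\beta_n(c)\in\cB\}$. For $c\in\Omega_{n-1}$ the solution is trapped up to $t_n$, by (a). Lemma \ref{trap}, Proposition \ref{cone} and \eqref{init} then give $\mathfrak a(t_n)\ge\mathfrak a(t_0)$. Hence $d\beta_n$ is invertible on $\Omega_{n-1}$, and
\begin{equation}\label{expand}
\|(d\beta_n)^{-1}\|\lec s_2^*(t_n)/s_J^*(t_0).
\end{equation}

We claim that $\beta_n:\Omega_n\to\cB$ is a diffeomorphism. Suppose this holds for $n$. By \eqref{b}, the map $\beta_{n+1}\circ\beta_n^{-1}$ on $\cB$ differs from $\rho^{\mathbb A}$ by much less than $\delta^{3/2}$. So it has degree one over every point of $\cB$. Its Jacobian does not vanish, and thus has a constant sign. Therefore each point of $\cB$ has exactly one preimage, which proves the claim for $n+1$. The case $n=0$ is the same, with $\beta_0$ compared to the identity on $2\cB$.

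So the $\Omega_n$ are nested nonempty compact sets. By \eqref{expand} and the convexity of $\cB$, their diameters tend to zero, uniformly in $\bv$. Their common point gives a solution that is trapped forever.

{\bf Step 2: general data.} We claim that for each $\bv\in\mathcal O$ there is exactly one $c(\bv)\in2\cB$ for which the solution with data $\mathcal R_{c(\bv)}\bv$ is trapped forever.

Take regular $\bv^k\to\bv$. Being trapped is a closed condition, so existence follows from Step 1 and compactness. Suppose $c$ and $c'$ both qualify. By (b) and the continuity of the flow, for each $n$ both lie in the set $\Omega_n$ of $\bv^k$ once $k$ is large. Hence $c=c'$.

Uniqueness and closedness show that $c(\bv)$ is continuous. Also $c(\bv^*(t_0))=0$.

{\bf Step 3: no return.} A solution that is trapped forever has $J$ bubbles. Conversely, let $\bv\in\mathcal O\cap\cS_J$. By \eqref{Mlim} and \eqref{energy}, its solution satisfies
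\[
\lim_{t\to\infty}\cM_K(t)=\tfrac12K(\cE-4\pi mJ).
\]
The same holds for $\bv^*$. Since $\cM_K$ and $\cE$ are continuous, it follows that $\cM_K(\infty)-\cM_K(t_0)=o(1)$, locally uniformly in $K$. Moreover $Z_K(t)$ is continuous in $L^2$ and tends to zero. So $\sup_{t\ge t_0}\int_{r^2\ge|I|}|Z_K|^2\to0$ as $|I|\to\infty$.

Proposition \ref{small}, applied on $[t_0,t]$ with $t\to\infty$, now gives $\int_{t_0}^\infty\cD=o(1)$. By Lemma \ref{close} and \eqref{unif}, the solution stays $o(1)$-close to a tower whose angles vary by $o(1)$. So $b(t)=o(1)$ for all $t\ge t_0$. By (a), the solution is trapped forever.

{\bf Step 4: the chart.} Let $\mathcal X$ consist of the profiles near $\bv^*(t_0)$ for which $\arg(v_1+iv_2)$ agrees with that of $\bv^*(t_0)$ at the $J-1$ points $y_2^*(t_0),\dots,y_J^*(t_0)$. This is a smooth submanifold of the Hilbert manifold $\cH$. The map $\mathcal R_c$ shifts these arguments by $\iota_jc_j$. So $(\bv,c)\mapsto\mathcal R_c\bv$ is a homeomorphism from a neighbourhood of $(\bv^*(t_0),0)$ in $\mathcal X\times\R^{J-1}$ onto a neighbourhood of $\bv^*(t_0)$ in $\cH$. By Steps 2 and 3, in these coordinates $\cS_J$ is the graph of the continuous function $c(\bv)$. Subtracting this function flattens the graph. \qed

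\section{Proof of the main theorem}\label{sec:main}

Global existence is part of Theorem \ref{asym}. On $\Sigma_m$ the number $J$ is odd, and $4\pi mJ\le\cE$. So $J$ is locally bounded, and $J=1$ when $\cE<12\pi m$.

For $J=1$, Theorem \ref{asym} gives the first statement of Theorem \ref{main}. For $J\ge3$, a bubble concentrates at the origin, so $\bu(t)$ has no uniform limit. By Theorem \ref{strata}, $\cS_1$ is open, and $\cS_3,\cS_5,\dots$ have codimensions $2,4,\dots$.

Suppose some nonempty open subset of $\Sigma_m$ misses $\cS_1$, and take a point of it where $J$ is smallest. By upper semicontinuity $J$ is constant near that point. This contradicts the positive codimension of $\cS_J$. So $\cS_1$ is dense.

Finally, any two points of $\cS_1$ are joined by a path in $\Sigma_m$. They therefore lie in a connected open set on which the energy, and hence $J$, is bounded. The stratum with the largest $J$ is closed in this set. If $J\ge3$, it is locally flat of codimension at least two, so removing it leaves a connected open set. After finitely many removals only points of $\cS_1$ remain. So $\cS_1$ is connected. \qed

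\section{Appendix: local wellposedness}\label{sec:lwp}

We prove Proposition \ref{lwp}, following the scheme of \cite{CSU,BIKT}. We use the classical theory \cite{SSB,DW,McG} in the following form. Data with $\bu_0-\hk$ in the Schwartz class have a unique local regular solution. It depends smoothly on parameters, and continues as long as $\nabla\bu\in L^2_tL^\infty_x$. The last fact follows from the covariant energy inequality $\frac d{dt}\|\nabla^k\bu\|_{L^2}^2\lec\|\nabla\bu\|_{L^\infty}^2\|\nabla^k\bu\|_{L^2}^2$. Polynomial weights and parameter derivatives are propagated by the same estimate, by induction.

{\bf The map $\bv\mapsto(A,B)$.} For $v_3\ge0$, let $\bE_0(\bv)$ be the parallel transport of $(1,i,0)$ from $\hk$ to $\bv$ along a meridian. On any half-line $[y_*,\infty)$ where $v_3\ge0$,
\begin{equation}\label{frame}
\bE=e^{i\omega}\bE_0(\bv),\qquad\nu=-e^{i\omega}(v_1+iv_2),\qquad\omega(y)=\pm\int_y^\infty\frac{\Im(\bar\nu\Psi)}{1+v_3},
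\end{equation}
with a fixed sign. This defines the frame for every $\bv\in\cH$. With the linear ODE for $\be$, it shows that the frame depends continuously on $\bv$, locally uniformly in $y$. So $(A,B)\in L^2\times L^2$ is continuous in $\bv$.

Conversely, suppose $(A,B)$ converges in $L^2$ along a sequence of profiles. By \eqref{comp}, $\mu$ and $\nu$ converge uniformly. By \eqref{frame}, so do $\bv$ and $\bE$ on a common half-line. The linear system $\bv_y=\Re(\Psi\bar\bE)$, $\bE_y=-\Psi\bv$ extends this to locally uniform convergence on $\R$. Then $\bv_y$ and $R\bv$ converge in $L^2$. So $\bv\mapsto(A,B)$ is a homeomorphism of $\cH$ onto a closed set.

{\bf The evolution.} Let $a=A/r$, $b=B/r$ and $\mu_0=\mu(-\infty)=\pm m$. By \eqref{comp}--\eqref{S},
\begin{gather*}
ia_t=r^{-2}\big(-\p_y^2+(1+\mu)^2-\mu_y\big)a+Sa,\qquad ib_t=r^{-2}\big(-\p_y^2+(1-\mu)^2+\mu_y\big)b+Sb,\\
\mu=\mu_0+\frac14\int_0^r(|a|^2-|b|^2)\,r'dr',\qquad S=-\frac12a\cdot b+\int_r^\infty a\cdot b\,\frac{dr'}{r'} .
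\end{gather*}
This is a closed system, with linear parts $H_{|1+\mu_0|}$ and $H_{|1-\mu_0|}$. The function $\mu$ is bounded in terms of $\|(a,b)\|_{L^2_x}$. By Hardy's inequality, $r^{-2}(\mu-\mu_0)$, $r^{-2}\mu_y$ and $S$ are bounded quadratic maps from $L^4_x$ to $L^2_x$.

So the usual contraction argument for the cubic equation applies in $C_tL^2_x\cap L^4_{t,x}$, by \eqref{str}. It gives local existence for all $L^2_x$ data, continuous dependence, the Strichartz bounds, and continuation while the $L^4_{t,x}$ norm is finite.

The functions $e^{i(1+\mu_0)\theta}a$ and $e^{i(1-\mu_0)\theta}b$ solve the free equation on $\R^2$ with forcing in $L^{4/3}_{t,x}$. By the spherically averaged endpoint estimate \cite{Tao}, such solutions lie in $L^2_tL^\infty_rL^2_\theta$. Hence $\nabla\bu\in L^2_tL^\infty_x$, and regular solutions persist as long as $(a,b)$ does.

For general data, approximate by regular data. The fields $(a,b)$ converge in $C_tL^2_x$ on compact subintervals of the maximal interval. So the profiles converge in $C_t\cH$, and the limit has all the stated properties. \qed

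\section{Appendix: the linear estimate}\label{sec:linear}

We prove Lemma \ref{linear}. Let $w_j=\varpi_jr^2/s_j^2$, so that $s_j^{-1}(\phi,\varphi_j)$ is a constant multiple of $\langle\phi,w_j\rangle$. Put
\[
\cV\phi=\sum_j\big(2m^2\varpi_j^2\phi+i\langle\phi,w_j\rangle w_j\big).
\]
This operator is bounded on $L^2(dy)$, uniformly in the centres. The equation becomes
\[
i\phi_t=H_m\phi-r^{-2}\cV\phi+F,\qquad F=F_1+F_2+ir^{-2}\sum_j\langle\phi,w_j\rangle w_j .
\]
The operator $-r^{-2}\cV$ is bounded on $L^2_x$ and has nonpositive imaginary part. Take $t_1=0$, extend $F$ by zero, and extend $\phi$ to $[0,\infty)$ by solving this equation. Then $\phi$ is bounded in $L^2_x$. By \eqref{str} on unit time intervals, $e^{-\epsilon t}\phi\in L^2(dt\,dy)$ for every $\epsilon>0$.

Let $\phi^0$ solve the same problem without $\cV$. By \eqref{str}, it suffices to show that $\|\phi\|_{L^2(dt\,dy)}\lec\|\phi^0\|_{L^2(dt\,dy)}$. For $\Im z>0$ the Fourier--Laplace transforms satisfy
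\[
(1-K_z\cV)\hat\phi(z)=\hat\phi^0(z),\qquad K_z=(H_m-z)^{-1}r^{-2}.
\]
By Plancherel's theorem, we need only show that $1-K_z\cV$ is bounded below on $L^2(dy)$, uniformly in $z$ and in widely separated centres.

Let $\kappa^2=-z$ with $\Re\kappa>0$. The kernel of $K_z$ with respect to $dy'$ is the product of modified Bessel functions $I_m(\kappa r_<)K_m(\kappa r_>)$. For $\Re x\ge0$ we have the standard bounds
\[
|I_m(x)|\lec\frac{e^{\Re x}|x|^m}{(1+|x|)^{m+1/2}},\qquad|K_m(x)|\lec\frac{e^{-\Re x}(1+|x|)^{m-1/2}}{|x|^m}.
\]
So the kernel is $O\big(e^{-|y-y'|/2}(1+|\kappa|r_<)^{-1}\big)$. It extends continuously to $\Re\kappa\ge0$. It equals $e^{-m|y-y'|}/(2m)$ at $\kappa=0$, and tends to zero as $\kappa\to\infty$.

Suppose the lower bound fails. Then there are $z_n$, centres whose gaps tend to infinity, and unit vectors $f_n$ with $f_n-K_{z_n}\cV_nf_n\to0$. The norm of $\cV_nf_n$ is bounded below. Since $w_j\lec\varpi_j^{1/3}$, so is $\|\varpi_j^{1/4}f_n\|_2$ for some $j$, along a subsequence. Rescale so that $y_j=0$, and pass to a further subsequence with $f_n\rightharpoonup f$ and $\kappa_n\to\kappa$, possibly infinite.

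By the kernel bound, $f_n\to f$ in $L^2_{\rm loc}$. So $f\ne0$, and $f=K\cV_0f$. Here $K$ has the limiting kernel, and $\cV_0$ is the $j$th term of $\cV$. In particular $\kappa$ is finite; put $z=-\kappa^2$.

As a limit of resolvents, $K$ satisfies $\Im\langle Kg,g\rangle\ge0$. Taking $g=\cV_0f$ gives $-|\langle f,w_j\rangle|^2\ge0$. Hence $\langle f,w_j\rangle=0$, and
\[
-f_{yy}+m^2(1-2\varpi_j^2)f=zr^2f .
\]
The operator on the left is nonnegative, since it annihilates the positive function $\varpi_j$. There are three cases.
\begin{itemize}
\item If $z\notin[0,\infty)$, then $f=K\cV_0f$ is an $L^2_x$ eigenfunction of a nonnegative self-adjoint operator, with eigenvalue $z$. This is impossible.
\item If $z=0$, then $f$ is a multiple of $\varpi_j$, and $\langle f,w_j\rangle=0$ forces $f=0$.
\item If $z>0$, the kernel formula shows that $f=cK_m(\kappa r)+o(r^{-1/2})$ as $r\to\infty$, and likewise for $f_r$. The Wronskian $\Im(\bar ff_y)$ is constant. It vanishes at $y=-\infty$, and is a nonzero multiple of $|c|^2$ at $y=+\infty$. So $c=0$ and $r^{1/2}f\to0$. But $r^{1/2}f$ solves a one-dimensional Schr\"odinger equation with positive energy and a potential integrable at infinity. Hence $f=0$.
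\end{itemize}
Each case is a contradiction. \qed

\end{document}
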